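\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{D\!\!\!\!/\,}
\newcommand{\wM}{\widetilde M}
\newcommand{\cF}{\mathcal F}
\newcommand{\bL}{\mathbf L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\qedsymbol}{q.e.d.}

\begin{document}

\title[A converse to the holographic principle]{A converse to the holographic principle: Dirac spectra of finite coverings detect non-negative scalar curvature on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact connected spin manifold with $n$-dimensional boundary $\Sigma$. Hijazi and Montiel proved that, if $M$ has non-negative scalar curvature and $\Sigma$ has induced metric $h$ and mean curvature $H>0$, then the first Dirac eigenvalue of $g=H^2h$ is at least $n/2$. We extend this inequality to all twists by flat unitary bundles over $M$, and show that for $n=2$ it then becomes a sufficient condition. Namely, let $M$ be any irreducible orientable three-manifold and $g$ any metric on its boundary. Then $g=H^2h$ for some metric on $M$ with non-negative scalar curvature and $H>0$ if and only if the first Dirac eigenvalue is at least $1$ on the boundary of every finite covering of $M$. Nothing is assumed about the genus or the conformal class. Likewise, the conformal class of $g$ is induced by a metric of positive scalar curvature with minimal boundary if and only if these eigenvalues are bounded away from zero. The converse is false for every $n\ge3$.
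\end{abstract}

\maketitle

\section{Introduction}

In \cite{HM}, Hijazi and Montiel found a spectral restriction on the boundaries of manifolds with non-negative scalar curvature. Let $M$ be a compact connected spin manifold of dimension $n+1\ge3$ with non-empty boundary $\Sigma$. For a metric $G$ on $M$, let $R$ be the scalar curvature, $h$ the induced metric on $\Sigma$ and $H$ the normalized inward mean curvature. We say that $G$ \emph{realizes} a metric $g$ on $\Sigma$ if
$$R\ge0,\qquad H>0,\qquad H^2h=g.$$
All constant multiples of $G$ realize the same $g$. Write $\lambda_1(g)$ for the first non-negative eigenvalue of the boundary Dirac operator of $g$. Their main result contains the following:

\begin{theorem}[\cite{HM}]\label{HM}
If $G$ realizes $g$, then $\lambda_1(g)\ge n/2$. Equality holds exactly when $(M,G)$ has a non-zero parallel spinor field.
\end{theorem}

From it they derived an inequality related to that of Shi and Tam \cite{ST}. Hyperbolic and spacetime versions were given in \cite{HMR1,HMR2}, and recent bounds and rigidity theorems for fill-ins can be found in \cite{AL,Ba,FHH,Ra}. All these results give necessary conditions on the boundary data. We ask instead which metrics $g$ are realized. The condition in Theorem \ref{HM} is far from sufficient, even on a solid torus (Remark \ref{torus}).

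A \emph{flat bundle} will always be a Hermitian vector bundle of finite rank with a flat unitary connection. If $E$ is a flat bundle over $M$, let $\lambda_1(g,E)$ be the first non-negative eigenvalue of the boundary Dirac operator twisted by $E$. Put
$$\lambda(M,g)=\inf_E\lambda_1(g,E),\qquad \Lambda(M,g)=\inf_{M'}\lambda_1(g'),$$
where $M'$ runs over the finite coverings of $M$, with the lifted spin structure, and $g'$ is the lift of $g$ to $\partial M'$. Passing to a finite covering amounts to twisting by a permutation representation, so
\begin{equation}\label{order}
\lambda(M,g)\le\Lambda(M,g)\le\lambda_1(g).
\end{equation}

Our main results are the following.

\begin{theorem}\label{twisted}
If $G$ realizes $g$, then $\lambda(M,g)\ge n/2$. Equality holds if and only if the universal covering of $(M,G)$ has a non-zero parallel spinor field. For $n=2$, this means that $G$ is flat.
\end{theorem}

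\begin{theorem}\label{converse}
Let $M$ be a compact connected orientable irreducible three-manifold with non-empty boundary $\Sigma$, with any spin structure, and let $g$ be any metric on $\Sigma$. The following are equivalent:
\begin{enumerate}
\item[(i)] $g$ is realized by a metric on $M$;
\item[(ii)] $\lambda(M,g)\ge1$;
\item[(iii)] $\lambda_1(g')\ge1$ on the boundary of every finite covering of $M$.
\end{enumerate}
If $\lambda(M,g)=1$, the realizing metric is flat, and it is unique up to constant factors and diffeomorphisms fixing $\Sigma$ pointwise.
\end{theorem}

\begin{theorem}\label{conformal}
For $M$ and $g$ as in Theorem \ref{converse}, we have $\lambda(M,g)=\Lambda(M,g)$, and the following are equivalent:
\begin{enumerate}
\item[(i)] $\Lambda(M,g)>0$;
\item[(ii)] $M$ is a handlebody and $\lambda(M,g)^2g$ is a metric realized by a flat metric on $M$;
\item[(iii)] $M$ has a metric with $R>0$ and $H=0$ which induces the conformal class of $g$.
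\end{enumerate}
\end{theorem}

Reducible three-manifolds are settled in Corollary \ref{reducible}. Remark \ref{higher} shows that the converse fails in every dimension $n\ge3$.

Theorem \ref{twisted} only combines the argument of \cite{HM} with the classical device of twisting (see \cite{LM}). The work lies in the converse, for which we know no precedent. We build flat metrics from eigenspinors by the spinorial Weierstrass representation \cite{KS,Fr}, which Ammann \cite{Am} used to turn first eigenspinors into periodic branched immersions. The datum $H^2h$ is equivalent to the conformal class together with the mean curvature half-density of \cite{KPP}. The nearest existence theory is that of Anderson \cite{An1,An2}, who prescribes the conformal class of $h$ and the function $H$.

A continuity method produces flat metrics along any path of boundary metrics without twisted harmonic spinors, provided that one starts from a flat metric. The main difficulty is to find such a path ending at $g$. We construct it on a large finite covering, by pinching the meridians one at a time, and then descend to $M$.

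\section{Preliminaries on twisted spinor fields}

We use the conventions of \cite{HM}. Thus $N$ is the inward unit normal, $A=-\nabla N$, $H=\frac1n\operatorname{tr}A$, and $\gamma$ is the Clifford multiplication on the spinor bundle $\mathbb SM$. The bundle $S=\mathbb SM_{|\Sigma}$ carries the multiplication $c(X)=\gamma(X)\gamma(N)$, the spin connection of $\Sigma$ and a Dirac operator $\D$. These depend only on the metric and the spin structure of $\Sigma$. We keep the same symbols after twisting by a flat bundle $E$ over $M$. Changing the spin structure of $M$ is such a twist, so it does not affect $\lambda(M,g)$.

The operator $\D$ interchanges the components $\varphi_\pm=\frac12(\varphi\pm i\gamma(N)\varphi)$. Its spectrum is therefore symmetric, and $\|\D\varphi\|\ge\lambda_1(g,E)\|\varphi\|$ in $L^2$. Under conformal changes,
\begin{equation}\label{cov}
\D_{u^2g}\big(u^{-\frac{n-1}2}\varphi\big)=u^{-\frac{n+1}2}\D_g\varphi .
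\end{equation}
A harmonic section $\psi$ of $\mathbb SM\otimes E$ satisfies the Reilly formula
\begin{equation}\label{reilly}
\int_\Sigma\Big(\langle\D_h\psi,\psi\rangle-\frac n2H|\psi|^2\Big)=\int_M\Big(|\nabla\psi|^2+\frac R4|\psi|^2\Big),
\end{equation}
and a parallel one satisfies $\D_h\psi=\frac n2H\psi$. There is exactly one smooth harmonic section with prescribed smooth $\psi_+$ along $\Sigma$, and the same holds for $\psi_-$. For trivial $E$ see \cite[Sections 3--6]{HM}. The proofs use only local identities, ellipticity, Green's formula and unique continuation, so they apply to every flat bundle.

When $n=2$, the bundle $S_+$ is a square root $K^{1/2}$ of the canonical bundle, and the harmonic sections of $S_+\otimes E$ are the holomorphic ones. The index vanishes, so $\lambda_1(g,E)=0$ exactly when $K^{1/2}\otimes E$ has a non-zero holomorphic section.

\section{A twisted holographic inequality}

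\begin{proposition}\label{basic}
If $G$ realizes $g$ and $E$ is a flat bundle over $M$, then $\lambda_1(g,E)\ge n/2$. The solutions of $\D_g\varphi=\frac n2\varphi$ are the sections $H^{-\frac{n-1}2}\psi_{|\Sigma}$ with $\psi$ parallel on $M$.
\end{proposition}

\begin{proof}
By (\ref{cov}), an eigenspinor of $\D_g$ with eigenvalue $t\ge0$ has the form $H^{-\frac{n-1}2}\varphi$, where $\D_h\varphi=tH\varphi$. By symmetry we may assume that $\int H|\varphi_+|^2\ge\int H|\varphi_-|^2$. Let $\psi$ be harmonic with $\psi_+=\varphi_+\ne0$. Then
$$\int_\Sigma\langle\D_h\psi,\psi\rangle=2t\Re\int_\Sigma H\langle\varphi_-,\psi_-\rangle\le t\int_\Sigma H\big(|\psi|^2-|\varphi-\psi|^2\big).$$
With (\ref{reilly}) this gives
\begin{equation}\label{deficit}
\int_M|\nabla\psi|^2+t\int_\Sigma H|\varphi-\psi|^2\le\Big(t-\frac n2\Big)\int_\Sigma H|\psi|^2 .
\end{equation}
So $t\ge n/2$. If $t=n/2$, then $\psi$ is parallel and restricts to $\varphi$. Conversely, parallel sections give eigenspinors by (\ref{cov}).
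\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}]
Only the equality case remains. The parallel spinor fields on the universal covering $\wM$ form a finite-dimensional unitary representation of $\pi_1M$. If it is non-zero and $E$ is associated with its dual, then $\mathbb SM\otimes E$ has a non-zero parallel section, and $\lambda_1(g,E)=n/2$.

Suppose that it is zero. Exhaust $\wM$ by compact connected Lipschitz domains. Their spaces of parallel spinor fields decrease and stabilize, so one such domain $W$, which we may take to project onto $M$, has none. By Rellich's theorem, $\|\psi\|_{L^2(W)}\le C\|\nabla\psi\|_{L^2(W)}$ for all spinor fields on $W$. Flat bundles are trivial on $\wM$, so we can apply this to the components of a twisted field. Together with the trace inequality for $|\psi|$, it yields $\int_\Sigma H|\psi|^2\le C'\int_M|\nabla\psi|^2$, with $C'$ independent of $E$. Now (\ref{deficit}) gives $\lambda(M,g)\ge\frac n2+\frac1{C'}$.

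Finally, a parallel spinor field forces the Ricci tensor to vanish, and a simply connected flat manifold has parallel spinor fields. This proves the assertion for $n=2$.
\end{proof}

\section{Coverings of handlebodies}

From now on $n=2$. In this section $M$ is a handlebody of genus $k$. Choose disjoint discs $D_1,\dots,D_k$ which cut $M$ into a ball, and call the curves $c_i=\partial D_i$ meridians. The group $\Gamma=\pi_1M$ is free, and a flat bundle is given by arbitrary unitary transition matrices $U_1,\dots,U_k$ across the discs. Any covering of $M$ is tiled by copies of the ball. Its \emph{graph} has the tiles as vertices and the lifted discs as edges.

The first lemma is a form of the density of finite representations of free groups, due to Lubotzky and Shalom \cite{LS}. We prove it with the matching argument from Maak's construction of invariant means.

\begin{lemma}\label{finite}
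If $M$ is a handlebody, then $\lambda(M,g)=\Lambda(M,g)$.
\end{lemma}

\begin{proof}
Let $E$ have rank $r$ and let $\varepsilon>0$ be small. Among the subsets of $U(r)$ whose points are at mutual distances at least $\varepsilon$ in operator norm, choose one, $P$, of largest cardinality. Fix $i$. For $P_1\subset P$, let $P_2$ be the set of points of $P$ at distance less than $\varepsilon$ from $U_iP_1$. Then $U_iP_1\cup(P\setminus P_2)$ is again $\varepsilon$-separated, so $|P_1|\le|P_2|$. Hall's marriage theorem gives a permutation $\pi_i$ of $P$ with $|\pi_i(x)-U_ix|<\varepsilon$ for all $x\in P$.

These permutations define a finite covering $M'$, perhaps disconnected, with tiles indexed by $P$. Use the frame $x$ on the tile $x$. The lift of $E$ then has transition matrices $\pi_i(x)^{-1}U_ix$, all within $\varepsilon$ of the identity. Hence it is isomorphic to the trivial bundle with a connection $d+\alpha$, where $|\alpha|\le C\varepsilon$ on $\partial M'$ and $C$ does not depend on $\varepsilon$. Lifting an eigenspinor, we get $\lambda_1(g')\le\lambda_1(g,E)+C\varepsilon$ for some component of $M'$. With (\ref{order}) this proves the lemma.
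\end{proof}

\begin{lemma}\label{cover}
Let $M^\circ$ be any covering of the handlebody $M$, and let $E$ be a flat bundle over $M^\circ$. Then $\|\D\varphi\|\ge\lambda(M,g)\|\varphi\|$ for every section $\varphi$ of $S\otimes E$ over $\partial M^\circ$ with $\varphi,\D\varphi\in L^2$.
\end{lemma}

\begin{proof}
By completeness we may assume that $\varphi$ is supported in the interior of a finite union $T$ of tiles. Let $V$ be the direct sum, over these tiles, of the spaces of parallel sections of $E$. Crossing those lifts of $D_i$ which have tiles of $T$ on both sides defines an isometry between two subspaces of $V$. Extend it to a unitary map $U_i$ of $V$. The $U_i$ define a flat bundle $E'$ over $M$. Since $\varphi$ vanishes near the remaining lifts of the discs, its restrictions to the tiles form a section of $S\otimes E'$ over $\Sigma$, with the same values of $\|\varphi\|$ and $\|\D\varphi\|$.
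\end{proof}

\section{Holomorphic spinors on planar surfaces}

Let $M$ be any compact orientable three-manifold and let $\Omega$ be a component of $\partial\wM$, with the lifted metric $g$. Closed curves in $\Omega$ bound in $\wM$, so their intersection numbers vanish and $\Omega$ is planar. By Koebe's theorem, $\Omega$ is conformally a domain in the Riemann sphere $\widehat\C$. By Dehn's lemma, its spin structure is the bounding one along every simple closed curve. It is therefore the one induced by any embedding in the sphere.

\begin{lemma}\label{planar}
Let $\Omega\subset\widehat\C$ be a domain with a complete conformal metric.
\begin{enumerate}
\item[(a)] Every square integrable holomorphic spinor on $\Omega$ vanishes.
\item[(b)] Suppose that $\|\D\varphi\|\ge t\|\varphi\|$ for some $t>0$ and all compactly supported $\varphi$. Then every smooth section of $K^{1/2}$ over $\widehat\C$ is square integrable on $\Omega$ for the complete metric.
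\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta$ be a meromorphic $1$-form on $\Omega$ with finitely many poles, integrable away from them. Completeness gives compactly supported cut-off functions $\chi_j$ exhausting $\Omega$ with $\sup|d\chi_j|\to0$. Thus $\int d\chi_j\wedge\eta\to0$, and the residues of $\eta$ add up to zero.

(a) If $u\sqrt{dz}\in L^2$ is holomorphic and $p\in\Omega\cap\C$, take $\eta=u^2dz/(z-p)$. We get $u(p)=0$.

(b) We may assume that $\infty\in\Omega$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ near $\infty$. The field $\D(\chi\sqrt{dz})$, extended by zero at $\infty$, is smooth with compact support. As $\D$ is essentially selfadjoint, it is invertible on $L^2$, so this field is $\D\varphi$ for a smooth $\varphi\in L^2$. Write $\chi\sqrt{dz}-\varphi=u\sqrt{dz}$. Then $u$ is holomorphic on $\Omega$ and $u(\infty)=1$. Taking $\eta=u^2dz/((z-p)(z-q))$ gives $u(p)^2=u(q)^2$, whence $u\equiv1$. So $\sqrt{dz}$ is square integrable away from $\infty$, which proves (b).
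\end{proof}

A spectral gap already determines the topology:

\begin{proposition}\label{topology}
If $M$ is irreducible and $\Lambda(M,g)>0$, then $M$ is a handlebody.
\end{proposition}

\begin{proof}
The group $\pi_1M$ is residually finite \cite{He}, so every compact subset of $\wM$ embeds in a finite covering. Hence
\begin{equation}\label{gap}
\|\D\varphi\|\ge\Lambda(M,g)\|\varphi\|\qquad\text{on }\partial\wM
\end{equation}
for compactly supported $\varphi$, and then whenever $\varphi,\D\varphi\in L^2$.

By the loop theorem, we can cut $M$ along disjoint discs so that every boundary component of the result is $\pi_1$-injective in $M$. If all these components are spheres, the pieces are balls and $M$ is a handlebody. Otherwise one of them, $\widehat Q$, has positive genus. It consists of a compact subsurface $Q\subset\Sigma$ and finitely many discs. A component $\widetilde Q$ of the preimage of $Q$ lies in a component $\Omega\subset\widehat\C$ of $\partial\wM$. It is the universal covering of $\widehat Q$ with the lifted discs removed.

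The group $\pi_1\widehat Q$ permutes the boundary circles of $\widetilde Q$ freely, with finitely many orbits. Choose one circle in each orbit. The part of $\Omega$ beyond it lies in a disc of $\widehat\C$ bounded by this circle. Attach these discs, and copies of them along the orbits, to $\widetilde Q$. This embeds $\Omega$ conformally and equivariantly in a simply connected Riemann surface $\widehat\Omega$ whose quotient is diffeomorphic to $\widehat Q$. So $\widehat\Omega$ is the plane or the unit disc. Let $\zeta$ be its coordinate, $g_0$ its Euclidean or Poincar\'e metric, and $d_0$ the distance from $\zeta=0$.

Take a smooth self-map of the quotient which is homotopic to the identity and collapses each disc to a point. Composing its equivariant lift with $d_0$ gives a function $r$ which is constant on each attached disc and differs from $d_0$ by a bounded amount. In particular $|dr|_g\le C$ on $\Omega$. Put $\varphi=e^{-\varepsilon r}\sqrt{d\zeta}$, so that $|\D\varphi|\le C\varepsilon|\varphi|$ on $\Omega$.

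We have $|\varphi|_g^2=(g_0/g)^{1/2}|\varphi|_{g_0}^2$. The first factor is invariant under $\pi_1\widehat Q$, and by Lemma \ref{planar}(b) it is integrable over $(\Omega/\pi_1\widehat Q,g)$. The second varies by a bounded factor on each translate of a compact fundamental domain in $\widehat\Omega$. Therefore
$$\int_\Omega|\varphi|_g^2\,dA_g\le C_\varepsilon\int_{\widehat\Omega}e^{-2\varepsilon d_0}|d\zeta|_{g_0}\,dA_{g_0}<\infty ,$$
where in the case of the disc we use $|d\zeta|_{g_0}=O(e^{-d_0})$. For small $\varepsilon$ this contradicts (\ref{gap}).
\end{proof}

\section{Flat manifolds with mean convex boundary}

In this section $M$ is a compact connected flat three-manifold with $H>0$, and $\delta$ is the distance to $\Sigma$. We start with a variant of Frankel's touching argument.

\begin{lemma}\label{segments}
Let $\sigma_1,\sigma_2$ be shortest segments from $\Sigma$ to an interior point $q$. Arbitrarily close to them there are straight segments $\sigma_1',\sigma_2'$ which start on $\Sigma$, have a common endpoint, and are shorter than $\delta(q)$.
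\end{lemma}

\begin{proof}
Let $e_i$ be the direction of $\sigma_i$ at $q$. In a flat chart along $\sigma_i$, the surface $\Sigma$ near the foot of $\sigma_i$ is the graph over $e_i^\perp$ of a function $b_i$, with $b_i(0)=0$, $db_i(0)=0$ and $\Delta b_i(0)=2H>0$. For small $v$, the segment parallel to $\sigma_i$ from $\Sigma$ to $q+v$ has length
$$\delta(q)+\langle v,e_i\rangle-b_i\big(v-\langle v,e_i\rangle e_i\big).$$
If $e_1+e_2\ne0$, take for $v$ a small negative multiple of $e_1+e_2$. Otherwise choose a small $w\perp e_1$ with $b_1(w)+b_2(w)>0$, and take $v=w+\frac12(b_1(w)-b_2(w))e_1$.
\end{proof}

\begin{proposition}\label{flat}
{\rm(a)} We have $\delta\le1/\min H$, and the normal exponential map embeds $\Sigma\times[0,1/\max|A|)$.

{\rm(b)} If $M_1,M_2$ are two such manifolds, every isometry $\partial M_1\to\partial M_2$ which preserves the shape operators extends uniquely to an isometry $M_1\to M_2$.
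\end{proposition}

\begin{proof}
(a) A normal geodesic cannot minimize beyond its first focal point, which gives the bound on $\delta$. Let $T$ be the least cut distance and suppose that $T<1/\max|A|$. A cut point at distance $T$ is not focal, so it is reached by two distinct shortest segments. The normal exponential map is a local diffeomorphism along both. Hence the segments of Lemma \ref{segments} lift to curves in $\Sigma\times[0,T)$ whose endpoints are distinct and have the same image. This contradicts the choice of $T$.

(b) Uniqueness is clear. Let $T$ be the supremum of those $t$ for which the given map extends to a Riemannian isometry $\Phi:\{\delta_1<t\}\to\{\delta_2<t\}$. The metric of a collar is determined by $h$ and $A$, so $T>0$. Suppose that $T<\infty$. Then $\Phi$ is defined on $\{\delta_1<T\}$, and $\delta_2\circ\Phi=\delta_1$.

Let $\delta_1(q)=T$ and let $\sigma$ be a shortest segment from the boundary to $q$. Its image ends at an interior point of $M_2$. So $\Phi$ continues from the foot of $\sigma$ to a local isometry $\Phi_\sigma$ on a thin neighbourhood of $\sigma$. A nearby segment from the boundary with length less than $T$ stays in $\{\delta_1<T\}$, and thus $\Phi=\Phi_\sigma$ near its endpoint. By Lemma \ref{segments}, the germ of $\Phi_\sigma$ at $q$ does not depend on $\sigma$. If points of $\{\delta_1<T\}$ tend to $q$, their shortest segments subconverge to some $\sigma$. Hence this germ agrees with $\Phi$ at all points of $\{\delta_1<T\}$ near $q$.

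By compactness, the germs extend $\Phi$ to a local isometry on $\{\delta_1<T+\varepsilon\}$, necessarily with $\delta_2\circ\Phi\le\delta_1$. The same applies to $\Phi^{-1}$. The two extensions are mutually inverse, because they are so near the boundary. This contradicts the definition of $T$.
\end{proof}

The next lemma, in the spirit of Rad\'o's theorem on minimal graphs, will exclude branch points.

\begin{lemma}\label{rado}
Let $F:\wM\to\R^3$ be a developing map and $\Pi$ the orthogonal projection onto a plane. Let $\beta\subset\Sigma$ be a smooth Jordan curve which is null-homotopic in $M$. If $\Pi\circ F$ restricts on a lift of $\beta$ to a smooth covering of a round circle, then this covering has one sheet.
\end{lemma}

\begin{proof}
By Meeks and Yau \cite{MY}, a null-homotopic Jordan curve in a strictly mean convex boundary spans a disc of least area, whose interior is embedded in the interior of $M$. Its conformal parametrization is smooth up to the boundary (see \cite{DHT}). Lifting and developing, we obtain a conformal harmonic map $u$ from the closed unit disc to $\R^3$, which is a stable minimal immersion in the interior.

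Centre the circle at the origin. The function $|\Pi u|^2$ is subharmonic, non-constant, and constant on the boundary. So it is smaller inside, and its outward derivative is positive by Hopf's lemma. Thus $\Pi u$ has rank two along the boundary. Let $w$ be the component of the unit normal of $u$ orthogonal to the plane. It has no zeros on the boundary, and we take it positive there.

The function $w$ solves the Jacobi equation $\Delta w+|A_u|^2w=0$. Hence $\min(w,0)$ has compact support and zero second variation. By stability it solves the Jacobi equation too, and so it vanishes by unique continuation. The maximum principle now gives $w>0$. Therefore $\Pi u$ is a local diffeomorphism between closed discs preserving interiors and boundaries. It is a covering, hence a diffeomorphism.
\end{proof}

\section{A continuity method for flat metrics}

Let $M$ be a handlebody and $\Omega=\partial\wM$. Put
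$$\mu(g)=\min\{\lambda_1(g,E_\rho)\,:\,\rho\in\operatorname{Hom}(\Gamma,SU(2))\}\ge\lambda(M,g),$$
where $E_\rho$ is the associated flat bundle of rank two. The set of representations is compact, so $\mu$ is continuous in the smooth topology. By (\ref{cov}), the condition $\mu(g)>0$ is conformally invariant. Let $\cF(M)$ be the set of metrics on $\Sigma$ having a constant multiple which is realized by a flat metric.

Recall that $S$ is a right quaternionic line bundle, with a parallel $\HH$-valued Hermitian product $(\,,\,)$ which is linear in the second variable. Clifford multiplication is $\HH$-linear. We orient $\Sigma$ so that $\gamma(e_1)\gamma(e_2)=\gamma(N)$ for positive orthonormal frames. Then $c(e_1)=-\gamma(e_2)$ and $c(e_2)=\gamma(e_1)$. Identify $SU(2)$ with the unit quaternions and $\R^3$ with $\Im\HH$. The bundle $S\otimes E_\rho$ is the complexification of the real bundle whose sections are the spinor fields $\psi$ on $\Omega$ with $a^*\psi=\psi\rho(a)^{-1}$ for $a\in\Gamma$. A \emph{ground state} of $g$ is a non-zero field of this kind, for some $\rho$, with $\D\psi=\mu(g)\psi$.

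The local part of the following lemma is the Weierstrass representation of \cite{KS,Fr}. Minimizing over $\rho$ closes the periods.

\begin{lemma}\label{weier}
Let $\mu=\mu(g)>0$ and let $\psi$ be a ground state. There is a map $f:\Omega\to\R^3$ with $df(X)=(\psi,\gamma(X)\psi)$. It is equivariant for an action $\hat\rho$ of $\Gamma$ by Euclidean motions, and
\begin{equation}\label{W}
|df(X)|=|\psi|^2|X|,\qquad \Delta_gf=2\mu\,(\psi,\gamma(N)\psi).
\end{equation}
Where $\psi\ne0$, it is an immersion with metric $|\psi|^4g$, unit normal $\nu=|\psi|^{-2}(\psi,\gamma(N)\psi)$ and mean curvature $\mu|\psi|^{-2}$.
\end{lemma}

\begin{proof}
The map $v\mapsto(\psi,\gamma(v)\psi)$ is a similarity of ratio $|\psi|^2$ from $T\Omega\oplus\R N$ to $\Im\HH$. Let $\xi$ be its restriction to $T\Omega$. Differentiating, we find
$$d\xi=-2\Im(\psi,\D\psi)\,dA=0,\qquad \operatorname{div}\xi=2\Im(\psi,\gamma(N)\D\psi).$$
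Also $a^*\xi=\rho(a)\xi\rho(a)^{-1}$. So it suffices to show that $\xi$ is exact. As $H_1(\Omega)$ is generated by the lifts of the meridians, we need only consider the period over one lift of each $c_i$.

Take an annulus around $c_i$, identified with one of its lifts, and a function $\chi$ on it which equals $0$ near one end and $1$ near the other. Let $v\in\Im\HH$. Define $\psi_s$ to be $\psi e^{s\chi v}$ on the annulus and $\psi$ elsewhere on $\Sigma$. This is a section for another flat $SU(2)$-bundle over $M$, obtained by changing the transition matrix $U_i$ by the factor $e^{\pm sv}$. By the definition of $\mu$,
$$0\le\|\D\psi_s\|^2-\mu^2\|\psi_s\|^2=2s\mu\Re\int(\psi,c(\nabla\chi)\psi)\,v\,dA+O(s^2).$$
So the linear term vanishes for every $v$. Since $(\psi,c(\nabla\chi)\psi)\,dA=-d\chi\wedge\xi$, the period is zero.
\end{proof}

\begin{lemma}\label{ground}
Suppose that a flat metric $G$ realizes $t^2g$, where $t>0$ is constant. Then $\mu(g)=\lambda(M,g)=t$. Every ground state is nowhere zero, and its map $f$ is the restriction of a developing map $F$ of a constant multiple of $G$, with $dF(N)=\nu$.
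\end{lemma}

\begin{proof}
We may take $t=1$. The parallel spinor fields $\Psi$ on $\wM$ form a quaternionic line, so each non-zero one is equivariant for some $\rho$. By Proposition \ref{basic}, $\mu(g)=\lambda(M,g)=1$ and the ground states are the fields $H^{-1/2}\Psi_{|\Omega}$. The parallel form $(\Psi,\gamma(\cdot)\Psi)$ is the differential of a developing map $F$ of $|\Psi|^4G$. Its restriction to $\Omega$ is $df$, because Clifford multiplication by a tangent vector for $g$ is $H$ times that for $h$. The formula for $\nu$ gives the last assertion.
\end{proof}

\begin{proposition}\label{continuity}
The set $\cF(M)$ is open and closed in $\{\mu>0\}$.
\end{proposition}

\begin{proof}
Let $g_j\to g$ smoothly, with $\mu(g)>0$. Take ground states $\psi_j$ of $g_j$ with unit norm over $\Sigma$. By compactness of $SU(2)^k$ and elliptic estimates, a subsequence converges smoothly to a ground state $\psi$ of $g$. Normalizing at a base point, we have $f_j\to f$ smoothly on compact sets, and $\hat\rho_j\to\hat\rho$.

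Suppose first that $g\in\cF(M)$, and let $F$ be given by Lemma \ref{ground}. Extend $f_j$ to maps $\bar f_j:\wM\to\R^3$ converging to $F$ smoothly on compact sets. Choose $\eta\in C_c^\infty(\wM)$ whose $\Gamma$-translates add up to $1$, and put
$$F_j(x)=\sum_{a\in\Gamma}\eta(a^{-1}x)\,\hat\rho_j(a)\bar f_j(a^{-1}x).$$
Then $F_j$ is $\hat\rho_j$-equivariant, extends $f_j$, and converges to $F$. For large $j$ it is an immersion on a compact fundamental domain, hence everywhere. It defines a flat metric on $M$, whose inward normal is mapped to $\nu_j$ by continuity. By Lemma \ref{weier}, this metric realizes $\mu(g_j)^2g_j$. Since the sequence was arbitrary, $\cF(M)$ is open.

Suppose now that all $g_j\in\cF(M)$. By Lemma \ref{ground}, $f_j$ extends to a developing map of a flat metric $G_j$ with mean convex boundary. We claim that $\psi$ has no zeros. By (\ref{W}), $f$ is non-constant and $|\Delta f|\le C|df|$. If $\psi(p)=0$, the Hartman--Wintner theorem \cite{HW} gives $f_z=vz^m+o(|z|^m)$ in a conformal coordinate at $p$, with $m\ge1$ and $0\ne v\in\C^3$. Conformality gives $v\cdot v=0$. So, for the projection $\Pi$ onto a suitable plane, we have a Taylor expansion
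$$\Pi(f-f(p))=bz^{m+1}+O(|z|^{m+2}),\qquad b\ne0.$$
For small $r>0$, the equation $|\Pi(f-f(p))|=r$ therefore cuts out transversally a small Jordan curve around $p$, which covers the circle $m+1$ times. The same is then true of $f_j$ for large $j$, contrary to Lemma \ref{rado}. This proves the claim.

Consequently the fundamental forms of $\Sigma$ for $G_j$ converge smoothly to those of $f$, whose mean curvature is positive. By Proposition \ref{flat}(a), the $(M,G_j)$ have bounded diameters and contain collars $\Sigma\times[0,4\tau]$ of a fixed width. On these collars the metrics converge smoothly. Use a fixed cut-off function on $[0,\tau]$ to make the metrics products near $\Sigma$, and form the doubles. These closed manifolds have bounded diameter, volume bounded below, and bounded curvature with all its derivatives. By the Cheeger--Gromov theorem, a subsequence converges smoothly after pulling back by diffeomorphisms. The embeddings of the doubled collars subconverge too, by the Arzel\`a--Ascoli theorem. So, by isotopy extension, the diffeomorphisms can be taken to be the identity on $\Sigma\times[-2\tau,2\tau]$. Take one half of the limit and undo the modification of the collar. We obtain a flat metric on $M$ whose boundary has the fundamental forms of $f$. It realizes $\mu(g)^2g$.
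\end{proof}

\section{Pinching the meridians of a large covering}

In this section $M$ is a handlebody of genus $k\ge1$ and $\lambda(M,g)>0$. By Lemma \ref{cover}, we may apply Lemma \ref{planar}(b) to $\Omega=\partial\wM\subset\widehat\C$.

Choose disjoint closed annuli $Y_i\subset\Sigma$ around the meridians, and lifts $\widetilde Y_i\subset\Omega$. The complement of $\widetilde Y_i$ in $\widehat\C$ consists of two discs. Let $Z_i^+$ and $Z_i^-$ be the closed discs obtained by adding one or the other to $\widetilde Y_i$. A collar of $\partial Y_i$ is thus identified with a collar of the boundary of $Z_i^+\sqcup Z_i^-$. Remove an interior point from each of $Z_i^\pm$. Give the punctured discs conformal metrics which equal $g$ near the boundary and are flat cylinders $[-1,\infty)\times\R/2\pi\Z$ near the punctures. Call their disjoint union $Y_i(\infty)$.

For $1\le L<\infty$, cut both cylinders at height $L/2$ and glue them together, respecting orientations. This gives an annulus $Y_i(L)$. We identify it with $Y_i$, continuously in $L$ and by the identity near the boundary. For $0\le L\le1$, let $Y_i(L)$ be $Y_i$ with the metric interpolating linearly between $g$ and that of $Y_i(1)$.

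Let $M'$ be a connected finite covering of $M$, and let $\mathcal E$ be the set of edges of its graph. Each $e\in\mathcal E$ corresponds to a lift $Y_e$ of some $Y_i$. For $\bL=(L_e)\in[0,\infty]^{\mathcal E}$, let $\Sigma'(\bL)$ be the surface obtained from $\partial M'$ by replacing each $Y_e$ with $Y_i(L_e)$. A flat $SU(2)$-bundle $E$ over $M'$ is trivial on $Y_e$, and the spin structure is the bounding one there. So $K^{1/2}\otimes E$ is defined on $\Sigma'(\bL)$. Call $\bL$ \emph{singular} if, for some such $E$, this bundle has a non-zero bounded holomorphic section. If all $L_e$ are finite, $\Sigma'(\bL)$ is $\partial M'$ with a metric $g'(\bL)$, and $\bL$ is singular exactly when $\mu(g'(\bL))=0$.

On a cylinder $[0,L]\times\R/2\pi\Z$, a holomorphic section has the form $\varphi=\sum_{m\in\Z+1/2}a_me^{m(s+i\theta)}$. Estimating the coefficients at the two ends, we get
\begin{equation}\label{decay}
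|\varphi(s,\theta)|\le\Big(\frac1{2\sinh\frac s2}+\frac1{2\sinh\frac{L-s}2}\Big)\sup|\varphi| .
\end{equation}
The factor is at most $1/\sinh1<1$ at distance $2$ or more from the ends. For $L=\infty$, a bounded section has only decaying terms. It is then square integrable and extends holomorphically across the puncture.

\begin{lemma}\label{limit}
Consider surfaces made of a fixed compact part, with smoothly converging metrics, and of finitely many cylinders as above, whose lengths converge in $[0,\infty]$. If each carries a non-zero bounded holomorphic section of some $K^{1/2}\otimes E$, then so does the limit. In particular, the singular set is closed in $[0,\infty]^{\mathcal E}$.
\end{lemma}

\begin{proof}
Normalize the sections to have supremum $1$. By (\ref{decay}), it is attained within distance $2$ of the compact part. The bundles subconverge because $SU(2)$ is compact. By elliptic estimates the sections subconverge on compact sets, and the limit is non-zero.
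\end{proof}

The key point is that a completely pinched meridian can be seen as part of an infinite covering, where the spectral gap is known. So no loss accumulates when the meridians are pinched in turn.

\begin{lemma}\label{edge}
There is a number $\ell$, depending only on the data chosen on $M$, with the following property. If the graph of $M'$ has no cycle shorter than $\ell$, then no $\bL$ with at most one coordinate outside $\{0,\infty\}$ is singular.
\end{lemma}

\begin{proof}
Let $\bL$ be singular, with section $\varphi$, and suppose that $L_{e'}\in\{0,\infty\}$ for all $e'\ne e$. Let $Y_e$ lie over $Y_i$. Cut $M'$ along every disc $e'\ne e$ with $L_{e'}=\infty$, and continue each side of the cut by the corresponding half of $\wM$. This gives a covering $M^\circ$ of $M$, whose graph has no new cycles. The bundle $E$ extends trivially over the added halves.

The added parts of $\partial M^\circ$ lie in copies of the sets $Z_j^\pm\cap\Omega$, and $\varphi$ extends holomorphically over the corresponding discs $Z_j^\pm$. So we may regard $\varphi$ as a holomorphic section on $(\partial M^\circ\setminus Y_e)\cup Y_i(L_e)$, and it is still non-zero by analytic continuation. By Lemma \ref{planar}(b), it is square integrable on $\partial M^\circ\setminus Y_e$ for the lift of $g$.

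Fix once and for all thin closed collars just outside the annuli in $\Sigma$, and let $V_e$ be the lifted collar around $Y_e$. Take a cut-off function $\chi$ of fixed shape which vanishes near $Y_e$ and equals $1$ outside $Y_e\cup V_e$. Lemma \ref{cover}, applied to $\chi\varphi$, gives
\begin{equation}\label{local}
\int_{\partial M^\circ\setminus Y_e}|\varphi|^2\le C\sup_{V_e}|\varphi|^2,
\end{equation}
where $C$ is independent of $M'$, $\bL$ and $E$. In particular, we can normalize $\varphi$ to have supremum $1$ on $Y_i(L_e)\cup V_e$.

If the lemma is false, there is a sequence of such data in which the length of the shortest cycle tends to infinity. We may assume that $i$ is fixed and that $L_e\to L\in[0,\infty]$. Larger and larger neighbourhoods of $Y_e$ in $\partial M^\circ$ are isometric to those of $\widetilde Y_i$ in $\Omega$, and $E$ is trivial on them. By (\ref{local}) and the normalization, a subsequence converges on compact sets to a $\C^2$-valued holomorphic spinor on
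$$(\Omega\setminus\widetilde Y_i)\cup Y_i(L).$$
By (\ref{decay}) the limit is non-zero, and by (\ref{decay}) and (\ref{local}) it is square integrable. But each component of this surface is complete and planar. This contradicts Lemma \ref{planar}(a).
\end{proof}

\begin{proposition}\label{virtual}
If the graph of $M'$ has no cycle shorter than $\ell$, then $g'\in\cF(M')$.
\end{proposition}

\begin{proof}
Increase the coordinates of $\bL$ from $0$ to $\infty$, one after another. By Lemma \ref{edge}, this compact path misses the singular set, which is closed by Lemma \ref{limit}. So the path still misses it when all coordinates are truncated at a large finite value $L$. Thus, for all large $L$, the metric $g'$ is joined within $\{\mu>0\}$ to $g_L=g'(L,\dots,L)$. This last metric consists of spheres with $2k$ holes, independent of $L$ and cylindrical near their boundaries, joined by cylinders of length $L$.

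We now make a flat model of the same shape. One can attach $2k$ thin round tubes to a Euclidean ball while keeping $H>0$ (compare \cite{LMi}). Indeed, on a surface of revolution $2rH=\frac d{dr}(r\sin\vartheta)$, where $r$ is the distance to the axis and $\vartheta$ the slope angle. The unit sphere has $r\sin\vartheta=r^2$. Continue it from a small radius $r_0$ by $r\sin\vartheta=\frac12(r^2+r_0^2)$ until it becomes vertical, at $r=1-\sqrt{1-r_0^2}$, and then by a cylinder. The profile is $C^1$ and piecewise smooth. Smoothing it preserves $H>0$, since $H$ is affine in its curvature. Rescale so that the tubes have radius $1$.

Take one such body for each vertex of the graph. Map the corresponding holed sphere onto its lateral surface by an orientation preserving diffeomorphism which is an isometry near the boundary. Join the bodies by solid tubes of length $L$, with the rotations for which these maps extend isometrically over the cylinders. The resulting diffeomorphism of boundaries matches two systems of discs cutting the manifolds into balls, so it extends to $M'$. We obtain a flat metric on $M'$ with $H>0$. Its boundary metric $h_L$ equals $g_L$ on the cylinders and does not depend on $L$ elsewhere.

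For large $L$, the segment from $g_L$ to $h_L$ lies in $\{\mu>0\}$. Otherwise Lemma \ref{limit} would give a non-zero bounded holomorphic section on a union of spheres with cylindrical ends, on which $E$ is trivial. This is excluded by (\ref{decay}) and Lemma \ref{planar}(a). Finally, a conformal path joins $h_L$ to $H^2h_L\in\cF(M')$. Proposition \ref{continuity}, applied to the handlebody $M'$, now gives $g'\in\cF(M')$.
\end{proof}

\section{The converse to the holographic principle}

\begin{proof}[Proof of Theorem \ref{conformal}]
If $\Lambda(M,g)=0$, then $\lambda(M,g)=0$ by (\ref{order}). So assume (i). By Proposition \ref{topology} and Lemma \ref{finite}, $M$ is a handlebody and $\lambda(M,g)=\Lambda(M,g)$. By Lemma \ref{ground}, assertion (ii) will follow once we show that $g\in\cF(M)$.

If $M$ is a ball, then $\mu>0$ for all metrics by Lemma \ref{planar}(a). The round metric lies in $\cF(M)$, and Proposition \ref{continuity} applies. Otherwise, since $\Gamma$ is residually finite, there is a finite normal covering $M'$ to which Proposition \ref{virtual} applies. Let $G'$ be a flat metric on $M'$ realizing a constant multiple of $g'$.

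If $a$ is a deck transformation, then $a^*G'$ realizes the same metric. By Lemma \ref{ground}, suitable constant multiples of $G'$ and $a^*G'$ induce the same fundamental forms on $\partial M'$. The constants agree, as the boundary areas do. By Proposition \ref{flat}(b), the restriction of $a$ to $\partial M'$ extends uniquely to an isometry of $G'$.

The lifts of all these isometries to $\wM$ form a group $\widehat\Gamma$ containing $\pi_1M'$ with finite index. Restriction to $\Omega$ identifies $\widehat\Gamma$ with $\Gamma$. Thus $\widehat\Gamma$ is torsion-free and acts properly discontinuously, hence freely. The quotient $\wM/\widehat\Gamma$ is a compact flat manifold with boundary $\Omega/\Gamma=\Sigma$, and it realizes a constant multiple of $g$. It is irreducible, being covered by a handlebody. The meridians $c_i$ are null-homotopic in it, so by Dehn's lemma they bound disjoint discs, which cut it into a ball. Therefore the identity of $\Sigma$ extends to a diffeomorphism $M\to\wM/\widehat\Gamma$. This proves (ii).

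Under a conformal change $u^4G$, the curvatures become
\begin{equation}\label{change}
u^{-5}(Ru-8\Delta u)\qquad\text{and}\qquad u^{-3}(Hu-2\partial_Nu).
\end{equation}
Given (ii), let $u>0$ be a first eigenfunction of $-\Delta$ for the flat metric, with the boundary condition $2\partial_Nu=Hu$. Its eigenvalue is positive because $H>0$, and (iii) follows. Given (iii), take $u$ close to $1$ in $C^2$ with $\partial_Nu<0$. The new metric has $R>0$ and $H>0$, so it realizes a metric conformal to $g$. By (\ref{cov}), a conformal change alters all the numbers $\lambda_1(g,E)$ by factors lying between two positive constants. Hence Theorem \ref{twisted} gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Theorem \ref{twisted} and (\ref{order}) show that (i) implies (ii) and that (ii) implies (iii). Assume (iii). By Theorem \ref{conformal}, $t=\lambda(M,g)\ge1$ and a flat metric $G$ realizes $t^2g$.

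If $t=1$, this proves (i). In that case every realizing metric is flat by Theorem \ref{twisted}, and uniqueness follows from Lemma \ref{ground} and Proposition \ref{flat}(b).

If $t>1$, put $b=\frac12(1-t^{-1})H>0$ and extend $b$ to a collar, constant along the normal segments. On $\Sigma$ we have $\Delta(b\delta)=-2Hb<0$, so $b\delta$ is strictly superharmonic on some collar $\{\delta\le\tau\}$. Choose a smooth concave non-decreasing function $\phi$ with $\phi(s)=s$ near $0$ which is constant for $s\ge\frac\tau2\min b$. Then $u=1+\phi(b\delta)$ extends by a constant to a smooth superharmonic function on $M$, with $u=1$ and $\partial_Nu=b$ on $\Sigma$. By (\ref{change}), the metric $u^4G$ has non-negative scalar curvature, positive near $\Sigma$, and mean curvature $H/t$. It realizes $g$.
\end{proof}

For the remaining three-manifolds, one only has to add the topological restriction found by Carlotto and Li. They proved in \cite[Theorem 1.1]{CL} that a compact connected orientable three-manifold with $R>0$ and $H>0$ is an interior connected sum of handlebodies, spherical space forms and copies of $S^2\times S^1$.

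\begin{corollary}\label{reducible}
Let $M$ be a compact connected orientable three-manifold with non-empty boundary which is not irreducible. A metric $g$ on $\partial M$ is realized if and only if $M$ is such a connected sum and $\lambda(M,g)>1$.
\end{corollary}

\begin{proof}
If $G$ realizes $g$, a small conformal change gives $R>0$ and $H>0$, so \cite{CL} applies. If $\lambda(M,g)$ were $1$, then $G$ would be flat by Theorem \ref{twisted}. But a compact orientable three-manifold with non-negative Ricci curvature and $H>0$ is a handlebody \cite{MSY}. Hence $\lambda(M,g)>1$.

Conversely, let $M_1$ be a handlebody summand. The group $\pi_1M$ retracts onto $\pi_1M_1$, so $\lambda(M_1,g)\ge\lambda(M,g)>1$. The preceding proof realizes $g_{|\partial M_1}$ by a metric with $R>0$ somewhere. The closed summands have metrics with $R>0$. The connected sum construction of Gromov and Lawson \cite{GL}, performed at interior points where $R>0$, finishes the proof.
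\end{proof}

\begin{remark}\label{torus}
The coverings cannot be omitted. Let $M$ be a solid torus and $g$ a flat metric in which the meridian geodesics have length $l$. The twisted eigenvalues are $\pm|\xi|$, where $\xi$ ranges over the constant $1$-forms with meridian period in $\pi+2\pi\Z$. So $\lambda(M,g)=\pi/l$, and $g$ is realized exactly when $l\le\pi$. Now take the lattice generated by the meridian $(l,0)$ and by $(l/2,\varepsilon)$. Both spin structures of $M$ are antiperiodic along $(0,2\varepsilon)$. Hence $\lambda_1(g)\ge\pi/(2\varepsilon)$ for both, however large $l$ is.
\end{remark}

\begin{remark}
In Theorem \ref{converse}(ii) one cannot restrict to $SU(2)$-bundles. Let $M$ be the exterior of a non-trivial knot, with the spin structure of $S^3$. A twisted harmonic spinor on the boundary torus requires holonomy $-1\in SU(2)$ along both the meridian and the longitude of the knot. But a representation which is central on the meridian is abelian, and so it is trivial on the longitude. Thus the $SU(2)$-twisted eigenvalues have a positive lower bound, which can be made large by scaling $g$. Yet $\lambda(M,g)=0$ by Proposition \ref{topology}. We do not know whether $\mu(g)>0$ implies $\lambda(M,g)>0$ when $M$ is a handlebody.
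\end{remark}

\begin{remark}\label{higher}
Theorem \ref{twisted} has no converse when $n\ge3$. The manifold $M=D^2\times S^{n-1}$ is simply connected, and its product metric has $R>0$ and $H>0$. Scale a product of round metrics $g$ on $S^1\times S^{n-1}$ so that $\lambda(M,g)=\lambda_1(g)=n/2$. We have $\D^2=-\partial_s^2+\D_{S^{n-1}}^2$. The first operator is antiperiodic, so it has two lowest modes. The lowest eigenspace of the second has dimension $2\operatorname{rank}S$, as it is spanned by the Killing spinors of both signs. Hence the eigenvalue $n/2$ of $\D$ has multiplicity $2\operatorname{rank}S$. A connected manifold has at most $\operatorname{rank}S$ independent parallel spinor fields, so by Proposition \ref{basic} the metric $g$ is not realized.
\end{remark}

\begin{thebibliography}{HMR2}

\bibitem[Am]{Am} B. Ammann, \emph{The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions}, Comm. Anal. Geom. 17 (2009), 429--479.

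\bibitem[AL]{AL} B. Ammann, S. Lockman, \emph{Rigidity for spin fill-ins with scalar curvature bounded from below}, arXiv:2608.06935.

\bibitem[An1]{An1} M. T. Anderson, \emph{Boundary value problems for metrics on 3-manifolds}, arXiv:1103.1152.

\bibitem[An2]{An2} M. T. Anderson, \emph{Conformal immersions of prescribed mean curvature in $\R^3$}, arXiv:1204.5225.

\bibitem[Ba]{Ba} C. B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.

\bibitem[CL]{CL} A. Carlotto, C. Li, \emph{Constrained deformations of positive scalar curvature metrics}, arXiv:1903.11772.

\bibitem[DHT]{DHT} U. Dierkes, S. Hildebrandt, A. J. Tromba, \emph{Regularity of Minimal Surfaces}, Springer, 2010.

\bibitem[FHH]{FHH} G. Frenck, B. Hanke, S. Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.

\bibitem[Fr]{Fr} T. Friedrich, \emph{On the spinor representation of surfaces in Euclidean 3-space}, J. Geom. Phys. 28 (1998), 143--157.

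\bibitem[GL]{GL} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HW]{HW} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953), 449--476.

\bibitem[He]{He} J. Hempel, \emph{Residual finiteness for 3-manifolds}, Ann. of Math. Stud. 111 (1987), 379--396.

\bibitem[HM]{HM} O. Hijazi, S. Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi-Tam type}, Asian J. Math. 18 (2014), 489--506; arXiv:1502.04859.

\bibitem[HMR1]{HMR1} O. Hijazi, S. Montiel, S. Raulot, \emph{A holographic principle for the existence of imaginary Killing spinors}, arXiv:1502.04091.

\bibitem[HMR2]{HMR2} O. Hijazi, S. Montiel, S. Raulot, \emph{On a Liu--Yau type inequality for surfaces}, arXiv:1502.04087.

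\bibitem[KPP]{KPP} G. Kamberov, F. Pedit, U. Pinkall, \emph{Bonnet pairs and isothermic surfaces}, Duke Math. J. 92 (1998), 637--644.

\bibitem[KS]{KS} R. Kusner, N. Schmitt, \emph{The spinor representation of surfaces in space}, arXiv:dg-ga/9610005.

\bibitem[LM]{LM} H. B. Lawson, M.-L. Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem[LMi]{LMi} H. B. Lawson, M.-L. Michelsohn, \emph{Embedding and surrounding with positive mean curvature}, Invent. Math. 77 (1984), 399--419.

\bibitem[LS]{LS} A. Lubotzky, Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. 347 (2004), 173--189.

\bibitem[MSY]{MSY} W. H. Meeks, L. Simon, S.-T. Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982), 621--659.

\bibitem[MY]{MY} W. H. Meeks, S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. 179 (1982), 151--168.

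\bibitem[Ra]{Ra} S. Raulot, \emph{Dirac eigenvalues and spacetime mean curvature estimates for DEC spin fill-ins}, arXiv:2609.08720.

\bibitem[ST]{ST} Y. Shi, L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002), 79--125.

\end{thebibliography}

\end{document}
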